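# Uniform boundedness for K3 surfaces over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the function-field forms, in characteristic zero, of the conjectures of Shafarevich and Várilly-Alvarado. For a non-isotrivial K3 surface over the function field of a curve, the discriminant of the Néron–Severi lattice and the order of the Brauer group modulo constants are bounded in terms of the gonality of the curve alone. We also prove the Green–Griffiths–Lang conjecture for the moduli spaces of K3 surfaces of large degree and of special cubic fourfolds of large discriminant.

## 1. Introduction

Shafarevich [Sh] conjectured that only finitely many lattices $\mathrm{NS}(\bar X)$ occur for K3 surfaces $X$ over number fields of bounded degree. Várilly-Alvarado [VA, Conjecture 4.6] conjectured that the order of $\mathrm{Br}(X)/\mathrm{Br}_0(X)$ is bounded in terms of this lattice and the degree, where $\mathrm{Br}_0$ denotes the constant classes. A question of this kind led Tanimoto and Várilly-Alvarado [TV] to prove that the moduli space $\mathcal C_d$ of special cubic fourfolds is of general type for large $d$.

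We prove both conjectures over function fields, where gonality plays the role of degree. Let $F$ be a field of characteristic zero, let $C/F$ be a smooth projective geometrically connected curve of genus $g$, and put $K=F(C)$. A surface $X/K$ is *non-isotrivial* if $\bar X=X_{\bar K}$ is not defined over $\bar F$.

**Theorem A.** *Let $X$ be a non-isotrivial K3 surface over $K$.*

1. *The numbers $|\operatorname{disc}\mathrm{NS}(\bar X)|$, $|\mathrm{Br}(\bar X)^{\mathrm{Gal}(\bar K/K)}|$ and $|\mathrm{Br}(X)/\mathrm{Br}_0(X)|$ are bounded in terms of the gonality of $C$ alone. In particular, only finitely many lattices $\mathrm{NS}(\bar X)$ occur in each gonality.*
2. *If the Galois group acts trivially on $\mathrm{NS}(\bar X)$, then $|\operatorname{disc}\mathrm{NS}(\bar X)|$ and the exponent of $\mathrm{Br}(\bar X)^{\mathrm{Gal}(\bar K/K)}$ are at most $c(g+1)^3$, for an effective absolute constant $c$.*

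Nothing is assumed about the polarization, the Picard rank, or the number and type of the singular fibres.

**Theorem B.** *The same bounds on $\mathrm{NS}(\bar X)$ and $\mathrm{Br}(\bar X)^{\mathrm{Gal}(\bar K/K)}$ hold for non-isotrivial abelian surfaces.*

*Moreover, let $E,E'$ be elliptic curves over $K$ that are not both isotrivial and are not isogenous over $\bar K$. If $E[N]\cong E'[N]$ for an integer $N$, then $N\le c(g+1)^{3/2}$, and $N$ is also bounded in terms of the gonality of $C$.*

**Theorem C.** *Let $Y$ be either the moduli space of quasi-polarized K3 surfaces of degree $d$, or the orthogonal modular variety containing the normalization of $\mathcal C_d$ as a dense open subset. For $d$ larger than an effective constant, there is a finite union $Z\subset Y$ of Noether–Lefschetz divisors such that:*

1. *every positive-dimensional irreducible subvariety of $Y$ not contained in $Z$ is of general type;*
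2. *every entire curve in the Baily–Borel compactification lies in the union of $Z$ and the boundary.*

*A curve in $Y$ lying in no Noether–Lefschetz divisor has geometric genus at least $c'd^{1/3}-1$, with $c'>0$ absolute. The least gonality of such a curve tends to infinity with $d$. Hence so do the covering gonality and the degree of irrationality of $Y$.*

Our gonality bounds are ineffective, and we do not prove the conjectures over number fields.

### Previous results

Over number fields, the conjectures are known for CM surfaces (Orr–Skorobogatov [OS]). The $\ell$-primary Brauer bound is known in a fixed one-parameter family (Cadoret–Charles [CC]; see also [BBV]).

Over function fields, the case of Picard rank 19 concerns modular and Shimura curves, whose gonality is bounded below by Abramovich [Ab]. Bakker and Tsimerman [BT] proved the gonality bound on $N$ in Theorem B for prime $N$. Sajadi [Sa] bounded composite $N$ in terms of the genus for semistable curves. Full level structures were treated by Nadel, Hwang–To and Brunebarbe [Na, HT, Br], and certain compact Shimura surfaces by Li [Li]. Looper and Yap [LY] recently bounded torsion on abelian varieties in terms of gonality; see also [GG].

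The varieties $Y$ of Theorem C were known to be of general type for large $d$ [GHS, TV, Ma1]. Ma [Ma2] obtained partial results towards Lang's conjecture for orthogonal modular varieties. Upper bounds on degrees of irrationality are in [ABL]. To my knowledge, Theorems A–C are new beyond these cases.

### Method

Poisson summation for the Kudla–Millson form [KM], combined with Kudla's Green function [Ku], gives a nonnegative function on the base curve whose Laplacian is known exactly. The underlying modularity, including boundary terms, was established in [Ga, EGT]. We exploit its signs, in the spirit of the Cohn–Elkies bound [CE], at the scale where the lattice has covolume one.

This shows that singular fibres are rare when the discriminant is large. A third-moment inequality then gives the genus bound. For gonality we construct a second potential and use a lemma of Benjamini and Schramm [BS].

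## 2. Variations of K3 type

Let $L$ be an even lattice of signature $(n-2,2)$, with $n\ge3$. Put
$$Q(v)=\langle v,v\rangle,\qquad V=L\otimes\mathbb R,\qquad A=L^*/L,\qquad D=|A|.$$
Let $\mathcal D$ be a component of $\{[e]\in\mathbb P(V_{\mathbb C}):\langle e,e\rangle=0,\ \langle e,\bar e\rangle<0\}$, and let $O^+(L)$ be its stabilizer. An element $\gamma\in O^+(L)$ is *$k$-stable* if $k(\gamma-1)L^*\subset L$.

A *variation* on a smooth projective complex curve $C$ consists of a finite set $S\subset C$, a representation $\pi_1(C^\circ)\to O^+(L)$ where $C^\circ=C\setminus S$, and a nonconstant equivariant holomorphic map from the universal cover of $C^\circ$ to $\mathcal D$. Local monodromy is quasi-unipotent, and the period map extends over punctures with trivial monodromy [Sc]. We therefore assume that every point of $S$ has nontrivial monodromy.

The variation is *$k$-stable* if all its monodromy operators are. It is *generic* if its image lies in no $v^\perp$ with $0\ne v\in L$. Our central result is the following.

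**Theorem 2.1.** *Suppose $C$ carries a generic $k$-stable variation. Then:*

(a) *$D\le c(n,k)(g+1)^3$, with $c(n,k)$ effective;*

(b) *$D$ is bounded in terms of $n$, $k$ and the gonality of $C$.*

Constants implicit in $\lesssim$ and $\asymp$ depend only on $n$ and $k$, and in §5 also on the gonality.

### Hodge norms

A point $[e]\in\mathcal D$ splits $V=V_+\oplus V_-$, where $V_-$ is spanned by $\operatorname{Re}e$ and $\operatorname{Im}e$. Put
$$s_v=\langle v,e\rangle,\qquad R(v)=-Q(v_-)=\frac{2|s_v|^2}{|\langle e,\bar e\rangle|},\qquad \|v\|^2=Q(v)+2R(v).$$
Write $dd^c=\frac i{2\pi}\partial\bar\partial$, and let $\omega$ be the Chern form of the tautological line bundle $\lambda$. Then
$$dd^c\log R(v)=\omega+[s_v=0].$$

The Kähler form $\omega$ has nonpositive bisectional curvature, and its holomorphic sectional curvature is bounded above by a negative constant. By the Schwarz lemma, $C^\circ$ is hyperbolic and $\omega\lesssim dA$, where $dA$ is hyperbolic area. Thus
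$$h:=\int_{C^\circ}\omega\ \lesssim\ 2g-2+|S|.\tag{2.1}$$

We measure covolumes in the Hodge norm $\|\cdot\|$. The lattice $L$ has covolume $\sqrt D$, and for a primitive sublattice $W\subset L$,
$$\operatorname{covol}(W^\perp\cap L^*)=\operatorname{covol}(W)/\sqrt D.\tag{2.2}$$
For any Euclidean lattice $W$ of rank $r$, Poisson summation gives
$$\sum_{v\in W}e^{-\pi t^2\|v\|^2}\ge t^{-r}/\operatorname{covol}(W).\tag{2.3}$$

Along a holomorphic disc in $\mathcal D$, choose a lift $e(z)$ such that $\langle e,\bar e\rangle=-1$ and $\langle e',\bar e\rangle=0$ at a given point. At that point $e'\in V_+\otimes\mathbb C$. Set $\alpha=|\langle v,e'\rangle|^2$, $\beta=\langle e',\bar e'\rangle$ and $P=Q(v_+)$. Direct differentiation and Cauchy–Schwarz give
$$\omega=\beta\,\tfrac i{2\pi}dz\wedge d\bar z,\qquad |R_z|^2=2R\alpha,\qquad R_{z\bar z}=2\alpha+R\beta,\qquad \alpha\le P\beta.\tag{2.4}$$
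So $H=\|v\|^2=P+R$ satisfies
$$|H_z|^2\le2\beta H^2,\qquad 0\le H_{z\bar z}\le4\beta H.\tag{2.5}$$
In particular, $\log\|v\|$ is uniformly Lipschitz for the hyperbolic metric.

Call a group of automorphisms of the unit disc $\mathbb D$ *recurrent* if every invariant positive continuous superharmonic function is constant. The deck group of $C^\circ$ is recurrent.

**Lemma 2.2.** *Let $\mathbb D\to\mathcal D$ be nonconstant and holomorphic, and let $v_1,\dots,v_r\in V$. If $H=\sum\|v_j\|^2$ is invariant under a recurrent group, then every $s_{v_j}$ vanishes identically.*

*Proof.* Sum $P$, $R$ and $\alpha$ over $j$. Then $|H_z|^2\le8R\alpha$. Using $\alpha\le P\beta$ and the inequality of arithmetic and geometric means,
$$HH_{z\bar z}=(P+R)(4\alpha+2R\beta)\ge(6+4\sqrt2)R\alpha\ge\tfrac54|H_z|^2 .$$
So $H^{-1/4}$ is superharmonic, hence constant. Then $R\beta\equiv0$, so $R\equiv0$. ∎

**Lemma 2.3.** (a) *Let $\gamma$ be $k$-stable, and let $W_\gamma=L\cap(\gamma-1)V$ have rank $r$. Then $\operatorname{covol}(W_\gamma)^2\le\|k(\gamma-1)\|^r$, in the operator norm.*

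(b) *Consider a period map on $0<|q|<1$ with $k$-stable monodromy of infinite order, and put $x=\log|q|^{-2}$. There is a nonzero sublattice $W\subset L$ with $\operatorname{covol}(W)\lesssim1/x$ for large $x$.*

*Proof.* (a) The kernel of $\gamma-1$ is $W_\gamma^\perp$. So $k(\gamma-1)$ injects $L^*/(W_\gamma^\perp\cap L^*)$ into $W_\gamma$. In the quotient norm, the source has covolume $1/\operatorname{covol}(W_\gamma)$. Comparing covolumes gives the claim.

(b) A bounded power of the monodromy is $\gamma=\exp N$, with $N\neq0$ nilpotent. The circle $|q|^2=e^{-x}$ has hyperbolic length $\lesssim1/x$, so $\|\gamma^{\lfloor x\rfloor}\|\lesssim1$. The logarithm is a fixed polynomial on unipotent matrices, so $\|N\|\lesssim1/x$. Since $N$ is skew, its rank is at least two. Now apply (a). ∎

### Green's formula

Choose a coordinate disc $|q|<1$ at each $s\in S$. Let $M_s(f,x)$ be the average of $f$ over the circle $|q|^2=e^{-x}$, and let $C_x$ be the complement of the discs bounded by these circles. If $dd^cf$ is a measure on $C^\circ$, then for almost every $x$,
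$$\frac d{dx}\sum_sM_s(f,x)=\int_{C_x}dd^cf .$$
Thus, if $dd^cf$ is finite,
$$\lim_{x\to\infty}\frac1x\sum_sM_s(f,x)=\int_{C^\circ}dd^cf.\tag{2.6}$$
The same formula shows that if $f\ge0$ and the positive part of $dd^cf$ is finite, then $dd^cf$ is finite and has total mass $\ge0$.

## 3. The theta potential

Define
$$\xi(v)=\int_1^\infty e^{-\pi(Q(v)+2uR(v))}\frac{du}u=e^{-\pi Q(v)}E_1(2\pi R(v)),$$
where $E_1$ is the exponential integral. The function $t\mapsto e^{\pi t^2\|v\|^2}\xi(tv)$ is nonincreasing for $t>0$. The elementary bounds $(1+y)^{-1}\le e^yE_1(y)\le\log(1+1/y)$ give
$$e^{-3\pi\|v\|^2}\le\xi(v)\le e^{-\pi\|v\|^2}\log\Big(1+\frac1{2\pi R(v)}\Big).\tag{3.1}$$

By (2.4),
$$dd^c\xi(v)+e^{-\pi Q(v)}[s_v=0]=\varphi(v),\qquad \varphi(v):=(4\pi\alpha-\beta)\,e^{-\pi\|v\|^2}\,\tfrac i{2\pi}dz\wedge d\bar z .$$
This is the Kudla–Millson form, and $\varphi(0)=-\omega$. The function $(4\pi y^2-1)e^{-\pi y^2}$ is minus its own Fourier transform. Splitting $e'$ into real and imaginary parts therefore gives $\hat\varphi=-\varphi$ for the Fourier transform on $(V,\langle\,,\rangle)$.

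Fix a generic variation. For a coset $\mu\in A$ and $t>0$, define on the universal cover
$$\Xi_{\mu,t}=\sum_{0\ne v\in\mu}\xi(tv),\qquad Z_{\mu,t}=\sum_{0\ne v\in\mu}e^{-\pi t^2Q(v)}[s_v=0].$$

**Lemma 3.1.** *The series $\Xi_{\mu,t}$ converges in $L^1_{\rm loc}$.*

*Proof.* The subspace $V_0=\{v\in V:s_v\equiv0\}$ is positive definite and monodromy invariant. By Lemma 2.2, applied to an orthonormal basis, it contains every subrepresentation that has an invariant inner product. Hence $V_0\otimes\mathbb C$ is the sum of all unitarizable irreducible subrepresentations of $V_{\mathbb C}$. It is thus a sum of isotypic components of the socle, and so is defined over $\bar{\mathbb Q}$.

By genericity $V_0\cap L^*=0$. Liouville's inequality now bounds $\operatorname{dist}(v,V_0)^{-1}$ by a polynomial in $\|v\|$, for $0\neq v\in L^*$. The functions $\log R(v)$ are bounded in $L^1_{\rm loc}$ as $v$ ranges over the unit sphere of $V/V_0$. Convergence follows from (3.1). ∎

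Put $\rho(t)=t^{-n}D^{-1/2}$ and $\mathbf e(\mu,\nu)=e^{2\pi i\langle\mu,\nu\rangle}$. Poisson summation gives
$$\sum_{v\in\mu}\varphi(tv)=-\rho(t)\sum_{\nu\in A}\mathbf e(\mu,\nu)\sum_{w\in\nu}\varphi(w/t).$$
Separating the zero vectors, we obtain
$$dd^c\Big(\Xi_{\mu,t}+\rho(t)\sum_\nu\mathbf e(\mu,\nu)\Xi_{\nu,1/t}\Big)=(\delta_{\mu,0}+\rho(t))\,\omega-Z_{\mu,t}-\rho(t)\sum_\nu\mathbf e(\mu,\nu)Z_{\nu,1/t}.\tag{3.2}$$

For $\mu=0$, the function on the left is nonnegative and descends to $C^\circ$. The key scale is
$$\tau=D^{-1/(2n)},\qquad\text{for which }\rho(\tau)=1.$$
At this scale (3.2) reads
$$dd^c\Xi=2\omega-\mathcal Z,\qquad \Xi=\sum_{0\ne v\in L}\xi(\tau v)+\sum_{0\ne w\in L^*}\xi(w/\tau)\ \ge0,\tag{3.3}$$
where $\mathcal Z=Z_{0,\tau}+\sum_\nu Z_{\nu,1/\tau}\ge0$. The same proof gives (3.3) as an identity of currents on $\mathcal D$ itself.

**Lemma 3.2.** *There is $c_1=c_1(n,k)>0$ such that, at any puncture with nontrivial $k$-stable monodromy $\gamma$,*
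$$\liminf_{q\to0}\ \Xi/x\ \ge\ \theta:=c_1D^{1/(2n)}-1 .$$

*Proof.* If $\gamma$ has infinite order, sum over the lattice $W$ of Lemma 2.3(b). By (3.1) and (2.3), $\Xi+1\gtrsim x/\tau$.

Suppose $\gamma$ has finite order $m$, which is bounded in terms of $n$. After the substitution $q=\zeta^m$, the period map extends to $\zeta=0$, and $\gamma$ fixes the limit point. Let $W=W_\gamma$, of rank $r\ge1$. At the limit point $\gamma$ is an isometry of the Hodge norm, so $\operatorname{covol}(W)^2\le(2k)^r$.

The operator $\gamma$ rotates the plane $V_-$. If the rotation is trivial, then $W\subset V_+$. Otherwise $W^\perp=\ker(\gamma-1)\subset V_+$. Accordingly, let $M$ be $\tau W$ or $\tau^{-1}(W^\perp\cap L^*)$. By (2.2), in both cases
$$\operatorname{covol}(M)=\tau^r\operatorname{covol}(W)\lesssim\tau .$$
Each $0\neq v\in M$ has $R(v)=O(|\zeta|^2)$, so $\xi(v)\ge e^{-\pi Q(v)}x/m-O(1)$. Summing over $v$ and using (2.3) gives
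$$\liminf\Xi/x\ge\big(\operatorname{covol}(M)^{-1}-1\big)/m .\qquad∎$$

Applying (2.6) to (3.3) gives the basic inequality.

**Proposition 3.3.** *For a generic $k$-stable variation,*
$$\mathcal Z(C^\circ)+\max(\theta,0)\,|S|\le2h .$$

## 4. The genus bound

**Proposition 4.1.** *For a generic $k$-stable variation with $D$ large in terms of $n$ and $k$, we have $h\gtrsim D^{1/3}$.*

*Proof.* Pass to a cover of bounded degree on which the monodromy is trivial on $A$ and on $L/3L$. This multiplies $h$ by a bounded factor. All local monodromy is now unipotent, and every $\Xi_{\mu,t}$ descends to $C^\circ$.

By (3.2) for $\mu=0$ and (2.6), all the masses $Z_{\mu,t}(C^\circ)$ are finite, and each $M_s(\Xi_{\mu,t},x)/x$ is bounded as $x\to\infty$. Choose a sequence $x\to\infty$ along which these quotients converge, for the finitely many $t$ used below. Call the limits $\kappa_{s,\mu}(t)$, and put
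$$c_\mu(t)=Z_{\mu,t}(C^\circ)+\sum_s\kappa_{s,\mu}(t)\ \ge0 .$$
Then (3.2) and (2.6) give
$$c_\mu(t)+\rho(t)\sum_\nu\mathbf e(\mu,\nu)\,c_\nu(1/t)=(\delta_{\mu,0}+\rho(t))\,h.\tag{4.1}$$
From now on $t=D^{-1/(6n)}$, so that $\rho(t)=D^{-1/3}$.

*Step 1: the third moment.* Let $p_\mu=(\delta_{\mu,0}+D^{-1/3})h$. By (4.1),
$$\sum_\mu(p_\mu-c_\mu(t))^3=\sum_{\nu_1+\nu_2+\nu_3=0}c_{\nu_1}(1/t)\,c_{\nu_2}(1/t)\,c_{\nu_3}(1/t)\ge0 .$$
For $p,c\ge0$ we have $(p-c)^3\le2p^3-c^3/8$. Therefore
$$\sum_\mu c_\mu(t)^3\le16\sum_\mu p_\mu^3\le144\,h^3.\tag{4.2}$$

*Step 2: the first moment.* By (4.1) at the scale $\tau$, we have $c_0(\tau)\le2h$. Group the vectors of $L$ into multiples of primitive vectors. The terms of $\Xi_{0,r}$ and $Z_{0,r}$ decrease along each ray, so $c_0(r)\le c_0(\tau)/4\le h/2$ whenever $r\ge4\tau$. For large $D$ this applies to $r=1/(3t)$. Summing (4.1) over $\mu$ at the scale $3t$ gives
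$$\sum_\mu c_\mu(3t)\ge D\rho(3t)\big(h-c_0(1/(3t))\big)\gtrsim D^{2/3}h.\tag{4.3}$$

*Step 3: comparison.* We claim that
$$c_\mu(3t)\lesssim c_\mu(t)^3.\tag{4.4}$$
Listing the zeros with multiplicity, we can write $Z_{\mu,t}(C^\circ)=\sum y_j$, where each $y_j$ has the form $e^{-\pi t^2Q(v)}\le1$. Then
$$Z_{\mu,3t}(C^\circ)=\sum y_j^9\le\Big(\sum y_j\Big)^3 .$$

At a puncture $s$, let $\delta=\delta(x)$ be the minimum of $\|v\|$ over all $v\in\mu$ and all points of the circle $|q|^2=e^{-x}$. The monotonicity of $e^{\pi t^2\|v\|^2}\xi(tv)$ gives, on this circle,
$$\Xi_{\mu,3t}\le e^{-8\pi t^2\delta^2}\,\Xi_{\mu,t}.$$
For large $x$ the circle is short, so at each of its points some $v\in\mu$ has $\|v\|^2\le\frac43\delta^2$. Sum over $v+W$, with $W$ as in Lemma 2.3(b), and pair $u\in W$ with $-u$. By (3.1) and (2.3), and since $t\le1$,
$$\Xi_{\mu,t}+1\ge e^{-3\pi t^2\|v\|^2}\sum_{u\in W}e^{-3\pi t^2\|u\|^2}\gtrsim x\,e^{-4\pi t^2\delta^2}.$$
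Average both estimates over the circle and eliminate $\delta$. This gives $\kappa_{s,\mu}(3t)\lesssim\kappa_{s,\mu}(t)^3$, and (4.4) follows.

Together, (4.2)–(4.4) give $D^{2/3}h\lesssim h^3$. ∎

**Proof of Theorem 2.1(a).** We may assume that $D$ is large. Proposition 3.3 gives $|S|\le2h/\theta$, so (2.1) gives $h\lesssim 2g-2$. Now apply Proposition 4.1. All the constants are effective. ∎

## 5. The gonality bound

### 5.1. A recurrence lemma

We use the following result of Benjamini and Schramm [BS, Lemma 2.3]. Let $P\subset\mathbb C$ be finite, and for $z\in P$ let $r_z$ be the distance from $z$ to $P\setminus\{z\}$. Call $z$ *$(\delta,s)$-supported* if the disc of radius $r_z/\delta$ about $z$ still contains at least $s$ points of $P$ after any disc of radius $\delta r_z$ is removed. Then, for $0<\delta<1$ and $s\ge2$, the proportion of $(\delta,s)$-supported points is at most $c(\delta)/s$.

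**Lemma 5.1.** *Let $U_i\to B_i=\mathbb C\setminus E_i$ be connected unramified covers of degree at most $d$, with $E_i$ finite and $|E_i|\ge2$. Let $X_i\subset U_i$ be Borel sets whose proportion of the hyperbolic area is bounded below.*

*After passing to a subsequence, there are universal coverings $p_i:\mathbb D\to U_i$ with $p_i(0)\in X_i$, and a recurrent group $\Lambda$, such that every $\gamma\in\Lambda$ is a limit of deck transformations $\gamma_i$ of $p_i$.*

*Proof.* The image of $X_i$ occupies a proportion of $B_i$ that is bounded below. By the collar lemma, this remains true after we discard the points of injectivity radius less than some fixed $\varepsilon>0$. Let $N_i$ be a maximal hyperbolically $1$-separated subset of what remains. By an area count, $N_i$ forms a proportion of $P_i=N_i\cup E_i$ that is bounded below.

Choose $s_2,s_3,\dots$ growing sufficiently fast. By the result just quoted, some $z_i\in N_i$ is not $(1/j,s_j)$-supported for any $j\ge2$. Apply an affine map so that $z_i=0$ and $r_{z_i}=1$.

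Along a subsequence, $E_i\cup\{\infty\}$ converges in the Hausdorff topology to a closed set $E\subset\mathbb P^1$ that does not contain $0$. By the choice of $z_i$, the set $E$ has at most one accumulation point in $\mathbb C$. So $E$ is countable.

We check that $|E|\ge3$. The set $E_i$ meets the disc $|z|\le3$. Otherwise the point of $P_i$ nearest to $0$ would be a point of $N_i$ at hyperbolic distance at most $\log2<1$. So $E$ contains some $e\in\mathbb C$. If $E=\{e,\infty\}$, then the circle through $0$ centred at $e$ would be an essential loop in $B_i$ with length tending to zero. This contradicts the bound on the injectivity radius.

By Hejhal's theorem [He], normalized universal covering maps converge locally uniformly under kernel convergence of hyperbolic domains. So the coverings $\mathbb D\to B_i$ based at $0$ converge to a universal covering of $\mathbb P^1\setminus E$. Its deck group $\Lambda'$ is recurrent, because $E$ is polar. By Hurwitz's theorem, each element of $\Lambda'$ is a limit of deck transformations of $B_i$.

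Lift these coverings to $p_i:\mathbb D\to U_i$ with $p_i(0)\in X_i$. The deck group of $p_i$ has index at most $d$ in that of $B_i$. Number its cosets. By a diagonal argument, we may assume that the approximations of each element of $\Lambda'$ eventually have a constant coset number. Hence a subgroup $\Lambda\subset\Lambda'$ of index at most $d$ consists of limits of deck transformations of $p_i$. It is recurrent, since finite covers of parabolic Riemann surfaces are parabolic. ∎

### 5.2. Reductions

Suppose that Theorem 2.1(b) fails. Take a sequence of generic $k$-stable variations on curves of bounded gonality, with $D\to\infty$. We usually suppress the index $i$ and pass to subsequences freely.

*We may assume that $k=1$ and $g\lesssim h$.* By [Ni, Corollary 1.12.3], $L$ embeds primitively in the even unimodular lattice $L_0$ of signature $(8n+2,2)$. After a cover of bounded degree, the monodromy is trivial on $A$, so it extends to $L_0$ by the identity on $L^\perp$. After a further such cover it is trivial on $L_0/3L_0$. We obtain a map, algebraic by [Bo], to the fixed modular variety of $L_0$ of level $3$.

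Replace $C$ by the smooth projective model of its image. This does not increase the gonality. On the new curve, $L^\perp$ is still the lattice of classes that are everywhere Hodge. The monodromy acts on this definite lattice through a finite group that is trivial modulo $3$, hence trivially. So $L$ defines a generic $1$-stable variation on the new curve.

Now $C$ is birational to a curve of degree $\lesssim h$ in a fixed projective embedding of the Baily–Borel compactification. Here we use that $h$ is the degree of $\lambda$ [Mu]. Let $\pi:C\to\mathbb P^1$ have bounded degree $d$. A general linear function $f$ of the affine coordinates satisfies $\mathbb C(C)=\mathbb C(\pi,f)$. Riemann's inequality gives $g\le(d-1)(\deg f-1)\lesssim h$.

*Removing the Noether–Lefschetz points of short vectors.* By Proposition 4.1, $h\to\infty$. Consider the following points of $C$:

- the points of $S$;
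- the poles and ramification points of $\pi$;
- the zeros of the $s_w$ with $0\ne w\in L^*$ and $Q(w)\le\tau^2$.

Each point of the last kind contributes at least $e^{-\pi}$ to $\mathcal Z$. By Proposition 3.3 and Riemann–Hurwitz, there are $\lesssim h$ points in all. Remove the fibres of $\pi$ through them, and call the result $U$. It is an unramified cover of degree $d$ of a punctured plane, and
$$\operatorname{area}(U)\lesssim h .$$
From now on, areas, distances and gradients refer to the hyperbolic metric of $U$.

Put $a=D^{-1/(2n-2)}$ and $b=\sqrt{a\tau}$. Then $a=o(b)$, $b=o(\tau)$ and $\tau=o(1)$.

**Lemma 5.2.** *Choose any universal coverings $\mathbb D\to U$, and nonzero $w,w'\in L^*$ of Hodge norm $O(b)$ at $0$. Along a subsequence, $s_w/s_{w'}$ converges locally uniformly, either to a constant in $\mathbb P^1$ or to a holomorphic map into the upper or lower half-plane.*

*Proof.* If $w$ and $w'$ are proportional, the ratio is constant. Otherwise, for fixed integers $(l,l')\ne(0,0)$, we eventually have $Q(lw+l'w')\le\tau^2$, so $ls_w+l's_{w'}$ has no zeros. Thus the ratios eventually omit each point of $\mathbb P^1(\mathbb Q)$, and form a normal family by Montel's theorem. A nonconstant limit omits $\mathbb P^1(\mathbb Q)$ by Hurwitz's theorem. Its image is open, so it omits $\mathbb P^1(\mathbb R)$. ∎

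### 5.3. A second potential

Let $\mathcal W=\{0\ne w\in L^*:Q(w)\le a^2\}$. Define functions on $U$ by
$$m=\min_{w\in\mathcal W}R(w),\qquad \ell=\min_{0\ne v\in L}\|v\|^2,\qquad \sigma^{-n}=b^{-2n}+\sum_{0\ne v\in L}\|v\|^{-2n},\qquad u=\log\frac\sigma m .$$
Clearly $\sigma\le\min(b^2,\ell)$, and a packing estimate gives $\sigma\asymp\min(b^2,\ell)$. By (2.5), $\log\sigma$ is uniformly Lipschitz and $|dd^c\log\sigma|\lesssim\omega$.

Locally, $m$ is the minimum of finitely many positive functions $R(w)$. Hence $dd^c\log m=\omega-\eta$ for a measure $\eta\ge0$, and
$$dd^cu=dd^c\log\sigma-\omega+\eta.\tag{5.1}$$

Two remarks will be used repeatedly. Where $u>0$, a vector $w$ realizing $m$ has $\|w\|^2\le a^2+2\sigma\le3b^2$. Also, a vector $j\in L$ with $\|j\|<1$ is isotropic, so $\|j\|^2=2R(j)$ everywhere.

**Lemma 5.3.** *For fixed $T$, we have $\omega(\{u\le2T\})=o(h)$.*

*Proof.* Suppose not. Since $\omega\lesssim dA$ and $\operatorname{area}(U)\lesssim h$, for some $\varepsilon>0$ the sets $\{u\le2T,\ \omega\ge\varepsilon\,dA\}$ have a proportion of the area that is bounded below. Apply Lemma 5.1 to these sets.

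Identify the spaces $L\otimes\mathbb R$ with a fixed $V$, so that $0\in\mathbb D$ has a fixed period point. The period maps subconverge to a nonconstant map. Below, all norms are taken at $0$.

For $\gamma=\lim\gamma_i\in\Lambda$, the monodromy operators of the $\gamma_i$ have bounded norm. We denote them also by $\gamma_i$. Lemma 2.2 gives:

> (∗) Let $v_i\to v$ be unit vectors. If for each $\gamma\in\Lambda$ we eventually have $\gamma_iv_i=\pm v_i$, then $v\in V_+$.

We show that $u(0)\to\infty$, which is a contradiction.

*Case 1: $\ell$ is bounded below.* Let $w_1,\dots,w_n$ realize the successive minima of $L^*$. We may assume that the first $r$ tend to zero and the others are bounded below. By Minkowski's second theorem, $r\ge1$ and $\|w_1\|^r=O(D^{-1/2})$.

For $l\le r$, the vector $(\gamma_i-1)w_l$ lies in $L$ by stability, and it tends to zero. So it eventually vanishes. By (∗), the span of $w_1,\dots,w_r$ subconverges to a subspace of $V_+$, so $r\le n-2$. Therefore
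$$\|w_1\|=O(D^{-1/(2n-4)})=o(a).$$
Hence $m\le a^2$, while $\sigma\asymp b^2$. So $u(0)\to\infty$.

*Case 2: $\ell\to0$.* Let $j_1,j_2$ realize the first two successive minima of $L$. If $\|j_2\|/\|j_1\|\to\infty$, then eventually $\gamma_ij_1=\pm j_1$. This contradicts (∗), since $j_1$ is isotropic.

So we may assume $\|j_2\|=O(\|j_1\|)$. The inner products of $j_1$ and $j_2$ are integers tending to zero. Thus the saturation $J$ of their span is an isotropic lattice of rank two and covolume $O(\ell)$. By (2.2), the lattice $J^\perp\cap L^*$ has covolume $O(\ell D^{-1/2})=O(\ell a^{n-1})$.

There is a Hodge-orthogonal decomposition $J^\perp=J_{\mathbb R}\oplus(J^\perp\cap V_+)$. For $w=j+y$ in this decomposition, $Q(w)=\|y\|^2$ and $R(w)=\|j\|^2/2$. Fix $\varepsilon'>0$. Since $\sigma\gtrsim b^2\ell$, the convex body
$$\{\|y\|\le a,\ \|j\|^2\le\varepsilon'\sigma\}$$
has volume $\gtrsim\varepsilon'a^{n-2}\ell$. By Minkowski's first theorem it eventually contains a nonzero vector of $L^*$. So $m\le\varepsilon'\sigma$. As $\varepsilon'$ was arbitrary, $u(0)\to\infty$. ∎

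**Lemma 5.4.** *For fixed $T$ and large $i$, we have $|\nabla u|\lesssim1$ almost everywhere on $\{0<u<2T\}$. The implied constant does not depend on $T$.*

*Proof.* Take any sequence of points in this set, and let $w$ realize $m$ at these points. It suffices to bound $|\nabla\log R(w)|$ there.

If $\ell\ge b^2$, then eventually $R(w)\ge e^{-2T}\sigma\ge a^2\ge Q(w)$. So $P\le2R$, and (2.4) gives the bound.

If $\ell<b^2$, let $j$ realize $\ell$ and put $f=s_w/s_j$. Then $R(w)=|f|^2\|j\|^2/2$. At our points, $|f|$ stays between positive constants depending on $T$. By Lemma 5.2, $f$ subconverges to a nonzero finite constant or to a map into a half-plane. By the Schwarz–Pick lemma, any such limit satisfies $|f'(0)|\le2|f(0)|$. This gives the bound. ∎

**Lemma 5.5.** *If $T=T_i\to\infty$, then $\eta(\{u>T\})=o(h)$.*

*Proof.* Let $B_r\subset\mathbb D$ be the closed hyperbolic disc of radius $r$ about $0$. For $z\in U$, pull back by a universal covering that sends $0$ to $z$, and put $N(z)=\eta(B_1\cap\{u>T\})$. Unfolding gives
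$$\int_UN\,dA=\operatorname{area}(B_1)\cdot\eta(\{u>T\}).$$
It therefore suffices to prove two statements:

(i) $N$ is bounded along every sequence of base points;

(ii) $N$ tends to zero along a subsequence of every sequence of base points supplied by Lemma 5.1.

Indeed, (ii) and Lemma 5.1 show that for each $\varepsilon>0$, the proportion of the area occupied by $\{N\ge\varepsilon\}$ tends to zero.

We start with an observation. *If $w\in\mathcal W$ and $R(w)/\sigma\to0$ along some points of $B_2$, then $\|w\|=O(b)$ and $R(w)/\sigma\to0$ locally uniformly on $\mathbb D$.* The first assertion is clear. If $\ell\ge b^2$ at the given points, then $\|w\|^2=o(\sigma)$ there, and we use the Lipschitz bounds. Otherwise let $j$ realize $\ell$ there. Then $s_w/s_j\to0$ at those points, hence locally uniformly by Lemma 5.2. Since $R(j)/\sigma$ is locally bounded, the observation follows.

Now take base points with $N>0$. Choose $x\in B_1$ with $u(x)>T$, and let $w$ realize $m(x)$. The function $\psi=\log(m/R(w))\le0$ satisfies $dd^c\psi=-\eta$. Testing against a cutoff function gives
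$$N\lesssim\max_{B_2}|\psi| .$$
Let this maximum be attained at $y$, and let $w'$ realize $m(y)$. The observation applies to $w$, and therefore also to $w'$. The ratio $f=s_{w'}/s_w$ satisfies
$$|f(x)|\ge1,\qquad |f(y)|^2=e^{\psi(y)}\le1 .$$
By Lemma 5.2, it subconverges to a constant of modulus one or to a map into a half-plane. In either case $\psi(y)$ stays bounded. This proves (i).

For (ii), let $\gamma=\lim\gamma_i\in\Lambda$. By stability, $v=(\gamma_i-1)w$ lies in $L$. It has norm $O(b)$, so it is isotropic. By the observation, at $0$ we have
$$\|v\|^2=2R(v)\le4R(\gamma_iw)+4R(w)=o(\sigma).$$
Since $\sigma\le\ell$, eventually $v=0$. The same holds for $w'$. So the limit of $f$ is $\Lambda$-invariant.

If this limit maps into a half-plane, the absolute value of its imaginary part is positive and harmonic, and hence constant by recurrence. So in all cases the limit is a constant, necessarily of modulus one. Thus $\psi(y)\to0$, which proves (ii). ∎

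**Proof of Theorem 2.1(b).** Let $T\to\infty$ so slowly that Lemmas 5.3 and 5.4 remain valid. Choose a smooth convex function $\chi\ge0$ that vanishes on $(-\infty,T]$, has $\chi'=1$ on $[2T,\infty)$, and satisfies $\chi''\le2/T$. By (5.1),
$$dd^c\chi(u)=\chi'(u)\,(dd^c\log\sigma-\omega+\eta)+\chi''(u)\,\tfrac i{2\pi}\partial u\wedge\bar\partial u .$$
This is a finite measure, by Lemmas 5.4 and 5.5.

Apply (2.6) on $U$ to the nonnegative functions $-\log\sigma$ and $\chi(u)$. The first gives $\int dd^c\log\sigma\le0$. The second then gives
$$0\le\int_U dd^c\chi(u)\le-h+O\big(\omega(\{u\le2T\})\big)+\eta(\{u>T\})+O\big(\operatorname{area}(U)/T\big).$$
The right side is $-h+o(h)$, a contradiction. ∎

## 6. Proofs of Theorems A and B

The groups $\mathrm{NS}(\bar X)$ and $\mathrm{Br}(\bar X)$, and the image of the geometric Galois group acting on them, are unchanged by extension of algebraically closed constant fields. To bound the discriminant and the invariant Brauer classes, we may therefore take $F=\mathbb C$.

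Spread $X$ out over an open subset of $C$. Let $H$ be the second integral cohomology of a very general fibre, with the negative of the cup product. It is even and unimodular, for both K3 and abelian surfaces. Put $T=\mathrm{NS}(\bar X)^\perp$. By local Torelli the period map is nonconstant, so $T$ carries a generic variation. Its discriminant is $D_T=|\operatorname{disc}\mathrm{NS}(\bar X)|$.

The monodromy acts on $\mathrm{NS}(\bar X)$ through a finite group of absolutely bounded order. Passing to the corresponding cover multiplies the gonality by at most that order, so we may assume the action is trivial. Since $T^*/T\cong\mathrm{NS}^*/\mathrm{NS}$, the variation on $T$ is then $1$-stable. Theorem 2.1 gives both bounds on $D_T$.

There is an equivariant isomorphism $\mathrm{Br}(\bar X)\cong T_{\mathbb Q}/T^*$. Let $\alpha\in T_{\mathbb Q}$ represent an invariant class of order $N$. Put
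$$\beta=D_T\,\alpha,\qquad L=\{v\in T:\langle v,\beta\rangle\in\mathbb Z\},\qquad\text{so that }L^*=T^*+\mathbb Z\beta .$$
We claim that $L$ is $1$-stable. Let $\gamma$ be a monodromy operator.

- The vector $v=(\gamma-1)\beta$ lies in $D_TT^*\subset T$. From $Q(\gamma\beta)=Q(\beta)$ we get $\langle v,\beta\rangle=-Q(v)/2\in\mathbb Z$. So $v\in L$.
- For $y\in T^*$, we have $(\gamma-1)y\in T$ and $\langle(\gamma-1)y,\beta\rangle=\langle y,(\gamma^{-1}-1)\beta\rangle\in\mathbb Z$. So $(\gamma-1)y\in L$.

The discriminant of $L$ is $D_L=D_T[L^*:T^*]^2\ge N^2/D_T$. Hence
$$N^2\le D_TD_L,\tag{6.1}$$
and Theorem 2.1 gives both bounds on the exponent. The order is then bounded too, because $\mathrm{Br}(\bar X)\cong(\mathbb Q/\mathbb Z)^n$ with $n\le21$.

For a K3 surface over the original field $K$, the kernel of
$$\mathrm{Br}(X)/\mathrm{Br}_0(X)\to\mathrm{Br}(\bar X)^{\mathrm{Gal}(\bar K/K)}$$
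embeds in $H^1(K,\mathrm{Pic}\,\bar X)$. This is the cohomology of a finite group acting faithfully on a lattice of rank at most $20$, so its order is absolutely bounded. This proves Theorem A and the first part of Theorem B.

Finally, take $X=E\times E'$. Then $\mathrm{NS}(\bar X)$ is the hyperbolic plane spanned by the two factors, so $D_T=1$ and $\mathrm{Br}(\bar X)[N]\cong\mathrm{Hom}(E[N],E'[N])$. An isomorphism $E[N]\cong E'[N]$ is an invariant class of order $N$. By (6.1), $N^2\le D_L$, and Theorem 2.1 completes the proof. ∎

## 7. Proof of Theorem C

We prove the statement for every $Y=\Gamma\backslash\mathcal D$, where $\Gamma\subset O^+(L)$ is a $k$-stable subgroup of finite index and $D$ is large in terms of $n$ and $k$. The Noether–Lefschetz divisors are the images of the divisors $s_v=0$, for $0\ne v\in L$.

Both cases of Theorem C have this form, with $n=21$ and $D=d$. For K3 surfaces, and for $\mathcal C_d$ with $d\equiv2\pmod6$, the group is $1$-stable. For $d\equiv0\pmod6$, it has an extra generator acting on $A=\mathbb Z/(d/3)\oplus\mathbb Z/3$ by $(-1,1)$ [TV, §6]. Replacing this generator by its negative leaves $Y$ unchanged and makes the group $3$-stable.

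**Curves.** Suppose $1\ne\gamma\in\Gamma$ fixes a point of $\mathcal D$. If $D>(2k)^n$, Lemma 2.3(a) shows that $W_\gamma\ne L$. As in Lemma 3.2, one of the nonzero rational subspaces spanned by $W_\gamma$ and $W_\gamma^\perp$ lies in $V_+$. There are finitely many conjugacy classes of such $\gamma$. So $\Gamma$ acts freely over the complement of a finite union $Z_0$ of Noether–Lefschetz divisors.

A curve lying in no Noether–Lefschetz divisor therefore carries a generic $k$-stable variation. Theorem 2.1 gives the assertions about its genus and gonality. They apply in particular to curves through a very general point, which gives the assertions about covering gonality and degree of irrationality.

**An effective divisor.** Let $\bar Y$ be a projective resolution of the Baily–Borel compactification that is an isomorphism over $Y\setminus Z_0$, such that the complement of $Y\setminus Z_0$ has simple normal crossings. Let $\Delta$ be the union of the components of the complement that have nontrivial monodromy. The variation extends to $\bar Y\setminus\Delta$.

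The form $\omega$ extends to a closed positive current on $\bar Y$, whose local potentials have at most $\log\log$ singularities along $\Delta$. Its class $\lambda$ is pulled back from an ample class on the Baily–Borel compactification [Mu].

Since $\Xi\ge0$, the function $-\Xi$ extends from $Y\setminus Z_0$ to a $2\omega$-plurisubharmonic function on $\bar Y$. By (3.3) and the support theorem, the current $2\omega-dd^c\Xi$ is a convergent positive combination of prime divisors. Each of them lies over a Noether–Lefschetz divisor or over the boundary. By Lemma 3.2, applied to very general transversal discs, each component of $\Delta$ has coefficient at least $\theta$.

Thus $2\lambda-\theta\Delta$ is a convergent positive combination of classes of such divisors in the finite-dimensional space $H^2(\bar Y,\mathbb R)$. Choose finitely many terms whose classes span all the others. A sufficiently small tail of the series can be absorbed by slightly changing their positive coefficients. Hence
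$$2\lambda\equiv\theta\Delta+B\tag{7.1}$$
for an effective real divisor $B$ supported on finitely many such divisors. Let $Z$ be the union of $Z_0$ and the Noether–Lefschetz divisors occurring in $B$.

**Subvarieties.** Let $f:W\to\bar Y$ be a smooth projective model of an $r$-dimensional subvariety not contained in $Z$, chosen so that $\Delta'=f^{-1}(\Delta)_{\rm red}$ has simple normal crossings.

Holomorphic bisectional curvature decreases on submanifolds. So, on $W\setminus\Delta'$, the local densities of the form $f^*\omega^r$ satisfy
$$dd^c\log(f^*\omega^r)\ge c_2f^*\omega,\qquad c_2=c_2(n)>0.\tag{7.2}$$
By the Schwarz lemma, $f^*\omega^r$ has at most Poincaré growth along $\Delta'$. It therefore defines a singular metric on $K_W+\Delta'$ whose local weights are bounded above, and whose curvature current is at least $c_2f^*\omega$. So $K_W+\Delta'-c_2f^*\lambda$ is pseudoeffective.

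By (7.1), $(2/\theta)f^*\lambda-\Delta'$ is also pseudoeffective. Hence so is $K_W-(c_2-2/\theta)f^*\lambda$. Since $f^*\lambda$ is big, $K_W$ is big once $\theta>2/c_2$.

**Entire curves.** We follow Nadel [Na]. By (7.1) and the $\partial\bar\partial$-lemma, there is a function $\psi$ on $\bar Y$ with
$$dd^c\psi=\theta[\Delta]+[B]-2\omega .$$
If $\delta$ is a local equation of $\Delta$, then $e^{2\psi/\theta}=O(|\delta|^3)$. In particular $\psi$ is bounded above.

An entire curve not contained in the union of $Z$ and the boundary lifts to a map $f:\mathbb C\to\bar Y$. Consider the pseudometric
$$\Omega=e^{2\psi\circ f/\theta}f^*\omega .$$
Since $f^*\omega$ has at most Poincaré growth at the points of $f^{-1}(\Delta)$, the form $\Omega$ extends continuously by zero across them. Where $\Omega$ is nonzero, (7.2) with $r=1$ gives
$$dd^c\log\Omega\ge(c_2-4/\theta)f^*\omega .$$
For $\theta>4/c_2$, the right side is at least a positive multiple of $\Omega$. The Ahlfors–Schwarz lemma then forces $\Omega=0$, so $f$ is constant. ∎

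## References

[Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, Int. Math. Res. Not. (1996).

[ABL] D. Agostini, I. Barros, K.-W. Lai, *On the irrationality of moduli spaces of K3 surfaces*, arXiv:2011.11025.

[BBV] D. Bragg, E. Brakkee, A. Várilly-Alvarado, *Moduli of lattice-polarized K3 surfaces and boundedness of Brauer groups*, arXiv:2510.11477.

[Bo] A. Borel, *Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem*, J. Differential Geom. 6 (1972).

[Br] Y. Brunebarbe, *A strong hyperbolicity property of locally symmetric varieties*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[BS] I. Benjamini, O. Schramm, *Recurrence of distributional limits of finite planar graphs*, Electron. J. Probab. 6 (2001).

[BT] B. Bakker, J. Tsimerman, *$p$-torsion monodromy representations of elliptic curves over geometric function fields*, Ann. of Math. 184 (2016).

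[CC] A. Cadoret, F. Charles, *A remark on uniform boundedness for Brauer groups*, arXiv:1801.07322.

[CE] H. Cohn, N. Elkies, *New upper bounds on sphere packings I*, Ann. of Math. 157 (2003).

[EGT] P. Engel, F. Greer, S. Tayou, *Mixed mock modularity of special divisors*, arXiv:2301.05982.

[Ga] L. García, *Kudla–Millson forms and one-variable degenerations of Hodge structure*, arXiv:2301.08733.

[GG] Z. Gao, K. Gu, *Uniformity in rational torsion and small points on abelian varieties*, arXiv:2608.22285.

[GHS] V. Gritsenko, K. Hulek, G. K. Sankaran, *The Kodaira dimension of the moduli of K3 surfaces*, Invent. Math. 169 (2007).

[He] D. Hejhal, *Universal covering maps for variable regions*, Math. Z. 137 (1974).

[HT] J.-M. Hwang, W.-K. To, *Uniform boundedness of level structures on abelian varieties over complex function fields*, Math. Ann. 335 (2006).

[KM] S. Kudla, J. Millson, *Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables*, Publ. Math. IHÉS 71 (1990).

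[Ku] S. Kudla, *Central derivatives of Eisenstein series and height pairings*, Ann. of Math. 146 (1997).

[Li] Z. Li, *Low genus curves on compact Shimura surfaces*, arXiv:2502.11582.

[LY] N. Looper, J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.

[Ma1] S. Ma, *On the Kodaira dimension of orthogonal modular varieties*, Invent. Math. 212 (2018).

[Ma2] S. Ma, *Special holomorphic tensors on orthogonal modular varieties and applications to the Lang conjecture*, arXiv:2109.10801.

[Mu] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[Na] A. Nadel, *The nonexistence of certain level structures on abelian varieties over complex function fields*, Ann. of Math. 129 (1989).

[Ni] V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).

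[OS] M. Orr, A. Skorobogatov, *Finiteness theorems for K3 surfaces and abelian varieties of CM type*, Compos. Math. 154 (2018).

[Sa] F. Sajadi, *Frey–Mazur theorem for semistable elliptic curves over function fields*, arXiv:2610.21529.

[Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

[Sh] I. Shafarevich, *On the arithmetic of singular K3-surfaces*, in Algebra and Analysis (Kazan, 1994), de Gruyter, 1996.

[TV] S. Tanimoto, A. Várilly-Alvarado, *Kodaira dimension of moduli of special cubic fourfolds*, J. Reine Angew. Math. 752 (2019).

[VA] A. Várilly-Alvarado, *Arithmetic of K3 surfaces*, in Geometry over Nonclosed Fields, Springer, 2017.
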